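# Ariki's theorem for cyclotomic BMW algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the decomposition numbers of the cyclotomic Birman–Murakami–Wenzl algebras over $\mathbb C$, at every level, for all cyclotomic parameters and every $q\ne\pm1$, including roots of unity. They are the coefficients of the $\imath$-canonical basis of an integrable highest weight module. We also grade these algebras and compute the graded characters of their simple modules. The main step is a comparison with singular Soergel bimodules for affine Weyl groups of large rank.

## 1. Introduction

### 1.1. The theorem

Fix $q\in\mathbb C^\times$ with $q^2\ne1$, and $u_1,\dots,u_r\in\mathbb C^\times$. Let $W_n$ be the cyclotomic BMW algebra with these parameters and admissible $\rho,\Omega$, in the conventions of Goodman [G]. By [G, §4], $\Omega$ is determined by $\rho$, and we may write
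$$\rho=-q\,u_1\cdots u_r\Big/\prod_{d\in D}d,\qquad D\subseteq\{q,-q\},\quad |D|\equiv r \pmod 2 .$$

Put $I=\{u_j^{\pm1}q^{2m}: 1\le j\le r,\ m\in\mathbb Z\}$, $\tau i=i^{-1}$, and $a_{ij}=2\delta_{ij}-\delta_{j,q^2i}-\delta_{i,q^2j}$. This Cartan matrix has components of type $A_\infty$ or $A^{(1)}_{e-1}$. Let $V$ be the integrable module for its quantum group over $\mathbb Q(v)$ with highest weight $\Lambda=\sum_j\varpi_{u_j}$. Write $v_\Lambda$ for the highest vector and $\{G(b)\}$ for the canonical basis. For a weight $\mu$ write $\mu_i=\langle\alpha_i^\vee,\mu\rangle$. On vectors of weight $\mu$ define
$$B_i=F_i+v^{\mu_i-\varsigma_i}E_{\tau i},\qquad 
\varsigma_i=\delta_{\tau i,q^2i}-\delta_{\tau i,i}+\delta_{i\in D}-\delta_{\tau i\in D}.$$
We have $\varsigma_i+\varsigma_{\tau i}=-a_{i,\tau i}$. The $B_i$ are the generators of a quasi-split $\imath$quantum group.

For a word $\mathbf i=i_1\cdots i_n$ put $B_{\mathbf i}=B_{i_n}\cdots B_{i_1}$. The vectors $B_{\mathbf i}v_\Lambda$ span $V$, and the $\imath$-bar involution is the antilinear map fixing them. The *$\imath$-canonical basis* of Bao and Wang [BW] consists of the unique $\imath$-bar invariant vectors
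$$G^\imath(b)\in G(b)+\sum_{b'}v\mathbb Z[v]\,G(b').$$

At $v=1$ we embed $V$ in the Fock space with basis the $r$-multipartitions, by $v_\Lambda\mapsto\emptyset$. A box of content $c$ in component $j$ has residue $u_jq^{2c}$. The operators $F_i$ and $E_i$ add and remove boxes of residue $i$.

The cell modules $C_n(\lambda)$ of $W_n$ are indexed by multipartitions of $n,n-2,\dots$. They are reductions of the generic simple modules. Let $1_{\mathbf i}\in W_n$ be the projection to the generalized eigenspace of the Jucys–Murphy elements with eigenvalues $\mathbf i$.

**Theorem A.**

1. $W_n$ has a $\mathbb Z$-grading in which the $1_{\mathbf i}$ have degree zero. It induces the Khovanov–Lauda–Rouquier (KLR) grading on the Ariki–Koike quotient.
2. The simple $W_n$-modules are the nonzero members of a family of graded modules $L_n(b)$. For every word $\mathbf i$ of length $n$,
$$B_{\mathbf i}v_\Lambda=\sum_b\dim_v\big(1_{\mathbf i}L_n(b)\big)\,G^\imath(b).$$
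3. If $L_n(b)\neq0$, then
$$G^\imath(b)\big|_{v=1}=\sum_\lambda\,[C_n(\lambda):L_n(b)]\;\lambda .$$
4. $G^\imath(b)\in G(b)+\sum_{b'} v\mathbb N[v]\,G(b')$.

By [G, §6], every finite-dimensional simple module of a complex affine BMW algebra factors through an Ariki–Koike algebra or an admissible cyclotomic BMW algebra. The same holds for the cell modules of a non-admissible cyclotomic algebra. So for $q^2\ne1$, Theorem A and Ariki's theorem determine the characters of all these simple modules, and the decomposition numbers without any admissibility assumption. We do not treat $q^2=1$ or positive characteristic.

### 1.2. Previous results

The model is Ariki's theorem for cyclotomic Hecke algebras [A] and its graded form [BK1, BK2]. For cyclotomic BMW algebras, cellularity and the classification of simple modules are known; see [G, RX, RSi] and the references there. Beyond that, the strongest results I know are the following.

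* For $r=1$, Rui and Song computed decomposition numbers from tilting modules of quantum groups [RS1].
* For the *degenerate* algebras over $\mathbb C$, decomposition numbers have been obtained from parabolic category $\mathcal O$ of finite type [ES, GR, RS2]. Roots of unity have no counterpart there.
* Gao, Rui and Song categorified $V$ at $v=1$ by the cyclotomic Kauffman category. They proposed relating decomposition numbers to $\imath$-canonical bases [GRS2, Introduction].
* The *degenerate* algebras were recently graded [GRS3, GRSW, BSW], using categorified $\imath$quantum groups [BSWW, BWW]. A non-degenerate version is stated as an expectation in [GRS3].

Theorem A solves the problem of [GRS2] for cyclotomic BMW algebras. To my knowledge, neither the grading nor a formula for the decomposition numbers at arbitrary level and arbitrary $q$ was known.

### 1.3. Method

Sections 2–3 extract the grading from the generic seminormal form, as Hu and Mathas did for Hecke algebras [HM]. Section 4 reduces Theorem A to positivity of this grading, one $q^2$-orbit at a time.

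Sections 5–6 treat orbits stable under $\tau$. We construct singular Soergel bimodules whose morphisms of bounded degree are all given by diagrams once the rank is large. Related finite-type constructions appear in [BSWW, BBE]. Our divisibility argument is in the spirit of [GKV], and our specialization is modelled on the antispherical localization of [LW].

Section 7 treats the other orbits. It categorifies the Demazure-module idea of Fang and He [FH], using Webster's red strands [We].

## 2. Weighted paths

Let $R=\mathbb C[h,z_1,\dots,z_r]$, with variables of degree $2$. A *label* is a pair $y=(i,x)$ consisting of a residue $i\in\mathbb C^\times$ and a linear form $x$. Put $\bar y=(\tau i,-x)$ and $y^+=(q^2i,x+h)$. For $y'=(j,x')$ put
$$\langle y,y'\rangle=\begin{cases}x-x'&i=j,\\ 1&i\ne j,\end{cases}
\qquad \beta(y,y')=\frac{\langle y',y^+\rangle}{\langle y',y\rangle}=\beta(\bar y',\bar y).$$

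Consider the graph of multipartitions. The directed edge adding a box of content $c$ to component $j$ has label $y=(u_jq^{2c},z_j+ch)$, and its reverse has label $\bar y$. We write $(\lambda;y)$ for an edge from $\lambda$, $\lambda y$ for its endpoint, and $(\lambda;y,y')$ for a two-step path. Such a path $p$ is *swappable* if it moves two different boxes and the moves can be made in the opposite order. The resulting path is denoted $sp$.

A *weighting* with values in an abelian group consists of functions $\kappa$ on directed edges and $\sigma$ on swappable paths, satisfying two conditions.

* **(W1)** $\kappa(\lambda y';y)\,\sigma(\lambda;y',y)=\kappa(\lambda;y)\,\sigma(\lambda y;\bar y,y')$ whenever $(\lambda;y,y')$ is swappable.
* **(W2)** If three steps can be made in any order, the two ways of reversing their order by three swaps give the same product of values of $\sigma$.

The *invariants* of a weighting are $\eta(\varepsilon)=\kappa(\varepsilon)/\kappa(\bar\varepsilon)$ and $\sigma(p)\sigma(sp)$. A *gauge* is a function $\gamma$ on directed edges, extended multiplicatively to paths. It multiplies $\kappa(\varepsilon)$ by $\gamma(\varepsilon)\gamma(\bar\varepsilon)$, and $\sigma(p)$ by $\gamma(sp)/\gamma(p)$.

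**Lemma 2.1.** Two weightings with the same invariants differ by a gauge. The same holds on the graph of multipartitions of size at most $L$.

*Proof.* Their ratio has trivial invariants, so after a gauge it has $\kappa=1$. Form the cube complex with a cube $[\lambda\setminus X,\lambda]$ for each set $X$ of removable boxes of $\lambda$. By (W1) and $\sigma(p)\sigma(sp)=1$, the function $\sigma$ is a cochain on oriented squares. By (W2) it is a cocycle.

Add the vertices in order of size. Each new vertex attaches one cube along the union of the faces not containing that vertex. Hence the complex is contractible. So $\sigma$ is the coboundary of some $\gamma$ with $\gamma(\bar\varepsilon)=\gamma(\varepsilon)^{-1}$. ∎

Now let the weighting take nonzero values in a field containing $R$. The *path space* of a word $\mathbf i$ consists of the functions on paths from $\emptyset$ with residues $\mathbf i$. Matrices act by $(X\varphi)(p)=\sum X_{pp'}\varphi(p')$. We use the following operators, at any position in a word.

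* The *dot* $x_t$ multiplies by the linear form of the $t$-th label.
* The *cap* deletes consecutive steps $\varepsilon,\bar\varepsilon$, with coefficient $\kappa(\varepsilon)$. The *cup* inserts them, with coefficient $\kappa(\bar\varepsilon)^{-1}$. Put $\mathsf e=\mathrm{cup}\circ\mathrm{cap}$.
* The *crossing* $\psi:ij\to ji$ has entries
$$\psi_{p,sp}=\sigma(p),\qquad \psi_{pp'}=\frac{\delta_{pp'}-\mathsf e_{pp'}}{x_1(p')-x_2(p)}\quad(p'\ne sp),\tag{2.1}$$
for two-step paths with the same endpoints.

A *diagram* is a composite of these operators. Diagrams preserve the endpoints of paths, and cups and caps satisfy the zigzag identities. A gauge conjugates all diagrams by a diagonal matrix.

Let $\mathsf u_j=(u_j,z_j)$, and $\mathsf d=(d,h/2)$ for $d\in D$. For a label $t=(i,x)$ with $x$ a variable, define
$$k_\emptyset(t)=\frac{\prod_{d\in D}\langle t,\mathsf d\rangle}{\prod_j\langle t,\mathsf u_j\rangle},\qquad 
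k_{\lambda y}(t)=k_\lambda(t)\,\frac{\beta(\bar y,t)}{\beta(y,t)}.\tag{2.2}$$
A weighting is *standard* if its values are homogeneous elements of $\operatorname{Frac}R$ and its invariants are
$$\eta(\lambda;y)=\operatorname*{Res}_{t=y}\ \beta(t,\bar t)\frac{k_\lambda(t)}{k_\lambda(\bar t)}\,dx,\qquad 
\sigma(p)\sigma(sp)=\beta(y,y')\beta(y',y)\tag{2.3}$$
for $p=(\lambda;y,y')$. Section 3 shows that a standard weighting exists. Let $\mathcal A$ be the category whose objects are words and whose morphisms are the $R$-linear combinations of its diagrams. By Lemma 2.1, $\mathcal A$ does not depend on the choice.

**Lemma 2.2.** The category $\mathcal A$ is graded. Dots have degree $2$, and $\psi:ij\to ji$ has degree $-a_{ij}$. The cup and cap on the letters $i,\tau i$, at a vertex of weight $\mu$, have degree
$$1+\varsigma_i+\mu_{\tau i}-\mu_i.\tag{2.4}$$
There is a graded anti-involution of $\mathcal A$ that fixes words, dots and crossings and exchanges cups with caps.

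*Proof.* By (2.2) and (2.3), the number (2.4) equals $\frac12\deg\eta$. It depends only on $i$ and the preceding letters.

The transposed operators belong to the weighting $\kappa^t(\varepsilon)=\kappa(\bar\varepsilon)^{-1}$, $\sigma^t(p)=\sigma(sp)$. This has the same invariants, so Lemma 2.1 gives the anti-involution.

Next, $\deg(\kappa,\sigma)$ and the average of $\deg(\kappa,\sigma)$ and $\deg(\kappa^t,\sigma^t)$ are $\mathbb Q$-valued weightings with the same invariants. The gauge between them assigns degrees to paths. For these degrees, cups and caps have degree $\frac12\deg\eta$, and the entries $\sigma(p)$ have degree $-a_{ij}$. The other entries in (2.1) also have degree $-a_{ij}$, because $\varsigma_i+\varsigma_{\tau i}=-a_{i,\tau i}$. ∎

## 3. The grading on the BMW algebra

Put $\hat R=\mathbb C[[h,z_1,\dots,z_r]]$, $\mathbf q=qe^{h/2}$ and $\theta=\mathbf q-\mathbf q^{-1}$. For $y=(i,x)$ put $\hat y=ie^x$. Define
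$$\hat\beta(y,y')=\frac{\mathbf q^{-1}\hat y'-\mathbf q\hat y}{\hat y'-\hat y},\qquad
\hat k_\emptyset(t)=\hat t^{\,(r-|D|)/2}\,\frac{\prod_{d\in D}(\hat t-\hat{\mathsf d})}{\prod_j(\hat t-\hat{\mathsf u}_j)},$$
and define $\hat k_\lambda$ by the recursion (2.2) with $\hat\beta$ in place of $\beta$. The ratios $\beta^\circ=\hat\beta/\beta$ and $k^\circ_\lambda=\hat k_\lambda/k_\lambda$ are invertible power series, and $\beta^\circ(y,y)=-\theta$.

Let $\mathcal K$ be the cyclotomic Kauffman category over $\hat R$ with parameters $\mathbf q,\hat{\mathsf u}_j$ and the admissible $\rho,\Omega$ given by $D$. Its objects are the integers $n\ge0$. Its morphisms are combinations of dotted tangles, and strands can be added on the right. The crossing $g$, the dots $Y_t$ and the cup-cap $\hat{\mathsf e}$ satisfy $g-g^{-1}=\theta(1-\hat{\mathsf e})$ and $gY_1g=Y_2$. We use three known facts.

**(K1)** The morphism spaces are free of finite rank and compatible with base change. The algebra $\operatorname{End}(n)$ is the cyclotomic BMW algebra [GRS1].

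**(K2)** Over $\operatorname{Frac}\hat R$, the Karoubi envelope is split semisimple, with simple objects $\mathsf L_\lambda$ indexed by multipartitions. Moreover $\mathsf L_\lambda\otimes1=\bigoplus_y\mathsf L_{\lambda y}$, and the last dot acts on $\mathsf L_{\lambda y}$ by $\hat y$ [GH, RX].

**(K3)** Let $\omega_a(\lambda)$ be the value of a loop with $a$ dots to the right of $\mathsf L_\lambda$. With $T=\hat t$,
$$\theta\sum_{a\ge0}\omega_a(\lambda)T^{-a}+\rho^{-1}-\frac{\theta T^2}{T^2-1}=-\hat\beta(t,\bar t)\,\frac{\hat k_\lambda(t)}{\hat k_\lambda(\bar t)} .$$
For $\lambda=\emptyset$ this is the admissibility condition [G, Definition 4.2], rewritten. The general case follows from the bubble slide formula [RX, SW]. That formula says that a step with eigenvalue $Y$ multiplies the left side by
$$\frac{(T-Y)^2(T-\mathbf q^2Y^{-1})(T-\mathbf q^{-2}Y^{-1})}{(T-Y^{-1})^2(T-\mathbf q^2Y)(T-\mathbf q^{-2}Y)} .$$

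The idempotents $1_{\mathbf i}$ split each object $n$ into words.

**Proposition 3.1.** Standard weightings exist, and $\mathcal K\cong\hat R\otimes_R\mathcal A$.

*Proof.* Choose embeddings $\mathsf L_{\lambda y}\to\mathsf L_\lambda\otimes1$. They give a faithful action of $\mathcal K$ on path spaces. The cap has entries $\hat\kappa(\varepsilon)$, so by the zigzag identity the cup has entries $\hat\kappa(\bar\varepsilon)^{-1}$. Put $\hat\sigma(p)=g_{p,sp}$.

Write $p=(\lambda;y_1,y_2)$ and $p'=(\lambda;y_1',y_2')$. The relation $gY_1-Y_2g=\theta Y_2(\hat{\mathsf e}-1)$ gives
$$g_{pp'}=\frac{\theta\hat y_2(\hat{\mathsf e}_{pp'}-\delta_{pp'})}{\hat y_1'-\hat y_2}\qquad(p'\neq sp).\tag{3.1}$$
On the span of $p$ and $sp$ we have $g^2=\theta g+1$. Therefore $\hat\sigma(p)\hat\sigma(sp)=\hat\beta(y_1,y_2)\hat\beta(y_2,y_1)\neq0$.

The tangle relation $(\mathrm{cap}\otimes1)g_2=(1\otimes\mathrm{cap})g_1^{-1}$, evaluated on the path $y,y',\bar y$, gives (W1). The braid relation gives (W2). Since $\omega_a(\lambda)=\sum_y\hat\eta(\lambda;y)\hat y^a$, the product $\theta\hat\eta(\lambda;y)$ is the residue at $y$ of the right side of (K3), with respect to $dx=dT/T$.

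The functions $\kappa^\circ(\lambda;y)=k^\circ_\lambda(y)$ and $\beta^\circ$ also form a weighting. For $\varepsilon=(\lambda;y)$ we have
$$\kappa^\circ(\bar\varepsilon)=-\theta\,k_\lambda^\circ(\bar y)/\beta^\circ(y,\bar y).$$
It follows that $(\kappa,\sigma)=(\hat\kappa/\kappa^\circ,\hat\sigma/\beta^\circ)$ has the invariants (2.3). Apply Lemma 2.1 in $(\operatorname{Frac}\hat R)^\times$ modulo homogeneous rational functions. After rescaling our embeddings, $(\kappa,\sigma)$ is standard.

It remains to compare the two sets of generators. On $\mathbf i$ we have $Y_t=i_te^{x_t}$. The two kinds of cups and caps differ by invertible power series in the dots.

On components of $g$ that do not swap the two residues, the denominator in (3.1) is invertible wherever the numerator is nonzero. On the component $ij\to ji$, the operators $(\beta^\circ)^{-1}g$ and $\psi$ have the same entries at $(p,sp)$. The other entries of $(\beta^\circ)^{-1}g$ are
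$$\frac1{e^{x_1'-x_2}-1}\left(\frac{-\theta}{\beta^\circ(y_1,y_2)}\,\delta_{pp'}-\frac{k^\circ_\lambda(y_1')}{k^\circ_\lambda(y_2)}\,\mathsf e_{pp'}\right).$$
Both fractions in the bracket equal $1$ at $x_1'=x_2$. So the pole cancels when we subtract (2.1), and
$$\psi=(\beta^\circ)^{-1}g+(\text{terms without crossings}),\tag{3.2}$$
where the extra terms are the identity and $\mathsf e$, decorated by power series in dots.

The dots are integral over $R$, with eigenvalues in the maximal ideal. Power series in them are therefore polynomials over $\hat R$. Thus $\mathcal K=\hat R\mathcal A$, which equals $\hat R\otimes_R\mathcal A$ by flatness. ∎

In particular, the morphism spaces of $\mathcal A$ are graded free of finite rank, and
$$A=\mathcal A/R_{>0}\mathcal A$$
is a graded form of the complex cyclotomic Kauffman category.

In the faithful polynomial representation of the affine Hecke algebra, $g$ acts by $\hat\beta\,s+\theta Y_2/(Y_2-Y_1)$. There formula (3.2), with $\mathsf e=0$, gives
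$$\psi^0f=\frac{f-sf}{x_1-x_2}\quad(i=j),\qquad \psi^0f=\beta\cdot sf\quad(i\ne j).\tag{3.3}$$
These are the KLR operators for $Q_{ij}=\beta(y,y')\beta(y',y)$, as in [BK1, R]. Hence dots and crossings satisfy the KLR relations wherever $\mathsf e=0$.

So the Ariki–Koike quotient $H_n$ of $W_n$ is a graded quotient of the cyclotomic KLR algebra. The two have the same dimension [BK1]. This proves Theorem A(1).

Let $\operatorname{Kar}\mathcal A$ be the closure of $\mathcal A$ under sums, summands and shifts. The *class* $[X]$ of an object is the vector in Fock space recording the multiplicities of the $\mathsf L_\lambda$ in $X$. We say that $X$ has *rank one* if $[X]$ is a single multipartition. In that case $\operatorname{End}X=R$.

**Lemma 3.2.** Let $X$ have rank one, and let $\mathbf i,\mathbf j$ be words. For each matching of their letters that is realized by a diagram, choose one such diagram, without dots or closed loops and with the fewest crossings. Then every diagram $\mathbf i\to\mathbf j$, placed to the right of $X$, is an $R$-combination of the chosen ones with dots at their ends.

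*Proof.* Use the straightening of dotted Kauffman tangles [GRS1]. Modulo tangles with fewer crossings, dots slide along strands, non-reduced tangles vanish, and reduced tangles with the same matching agree. Closed dotted loops slide to $X$, where they are scalars.

By (3.2), both sets of generators give the same filtration by number of crossings. Their leading terms differ by invertible series in dots. This proves the statement over $\hat R$. Now take homogeneous components. ∎

## 4. Reduction to positivity

### 4.1. Characters

Let $\Delta_m(n)$ be $A(m,n)$ modulo the morphisms that factor through objects smaller than $m$. We use the triangular decomposition of [GRS2, §§5.2, 6.3]. It gives $\Delta_m(m)=H_m$, shows that $\Delta_m(n)$ is a projective right $H_m$-module, and gives an exact sequence
$$0\to\Delta_{m-1}(n)\otimes_{H_{m-1}}H_m\to\Delta_m(n+1)\to\Delta_{m+1}(n)\to0.\tag{4.1}$$
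The first map adds a strand on the right. The second bends the last upper endpoint down.

We may bend with the homogeneous cap, since this changes the second map only by a natural automorphism of the last strand. Then (4.1) is graded on each residue component, with the shift (2.4).

By [BK2], normalized as in [KK], the Grothendieck group of graded projective $\bigoplus H_m$-modules is the integral form of $V$. Here $F_i=\operatorname{Ind}_i$ and $E_i=v^{1-\mu'_i}\operatorname{Res}_i$, where $\mu'$ is the target weight. The vector $G(b)$ is the class of the projective cover of a self-dual simple module $\mathsf D(b)$.

Write $(P,N)=\dim_v(P^*\otimes_{H_m}N)$, where $P^*$ is $P$ made into a right module by the anti-involution. Induction and restriction are adjoint for this pairing in both orders.

Put $\Delta(b)=\Delta_m\otimes_{H_m}\mathsf D(b)$. It has a simple head $L(b)$, whose lowest nonzero layer is $\mathsf D(b)$. The $L(b)$ are all the simple $A$-modules. They are self-dual, being determined by their lowest layers. The simple $W_n$-modules are the nonzero spaces $L_n(b)=L(b)(n)$.

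Let $X_b\in\operatorname{Kar}\mathcal A$ be the indecomposable object corresponding to $L(b)$. Define
$$P(b)=\sum_{b'}[\Delta(b'):L(b)]_v\,G(b').$$
These vectors form a basis of $V$, unitriangular with respect to $\{G(b)\}$.

**Proposition 4.1.** We have $B_{\mathbf i}v_\Lambda=\sum_b\dim_vL(b)(\mathbf i)\,P(b)$. Each $P(b)$ is $\imath$-bar invariant, and $P(b)|_{v=1}=[X_b]$.

*Proof.* We claim that $\dim_v(\Delta_m\otimes N)(\mathbf i)=(B_{\mathbf i}v_\Lambda,N)$ for every finite-dimensional graded $H_m$-module $N$. This is clear for the empty word.

Let $N$ have weight $\mu'$, and tensor (4.1) with $N$. On the word $\mathbf ij$, the outer terms are
$$(\Delta_{m-1}\otimes\operatorname{Res}_jN)(\mathbf i)\quad\text{and}\quad v^{1+\varsigma_{\tau j}+\mu'_j-\mu'_{\tau j}}(\Delta_{m+1}\otimes\operatorname{Ind}_{\tau j}N)(\mathbf i).$$
So appending $j$ applies $F_j+v^{\varsigma_{\tau j}+\mu'_j}E_{\tau j}$. With $\mu'=\mu+\alpha_{\tau j}$ the exponent is $\mu_j-\varsigma_j$. This operator is $B_j$, which proves the claim.

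Taking $N=\mathsf D(b')$ gives the first formula. Its coefficients are bar invariant because $L(b)$ is self-dual. So the antilinear map fixing every $P(b)$ fixes every $B_{\mathbf i}v_\Lambda$, and is the $\imath$-bar involution.

Counting paths gives $[\mathbf i]=B_{\mathbf i}\emptyset$ at $v=1$. Also $X_b$ occurs $\dim L(b)(\mathbf i)$ times in $\mathbf i$. Thus the linear map $P(b)|_{v=1}\mapsto[X_b]$ fixes a spanning set. ∎

If $L_n(b)\ne0$, Brauer reciprocity identifies $[C_n(\lambda):L_n(b)]$ with the coefficient of $\lambda$ in $[X_b]$. Theorem A therefore follows from
$$[\Delta(b'):L(b)]_v\in v\mathbb N[v]\qquad(b\ne b').\tag{4.2}$$

### 4.2. Positivity

Call a graded category *positive* if any finite family of indecomposable objects in its Karoubi envelope, distinct up to shift, can be shifted so that the following holds: the endomorphism algebra of their sum is nonnegatively graded, and its degree zero part is spanned by their identities. Positivity passes to quotients, to full subcategories of the Karoubi envelope, and to tensor products.

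**Theorem B.** The category $A$ is positive.

*Theorem B implies (4.2).* Let $c_{bb'}$ be the graded multiplicity of $L(b)$ in the projective cover of $L(b')$, where $b\neq b'$. Positivity gives an integer $s$ with $c_{bb'}\in v^{1+s}\mathbb N[v]$ and $c_{b'b}\in v^{1-s}\mathbb N[v]$. The anti-involution gives $c_{bb'}=c_{b'b}$, so $c_{bb'}\in v\mathbb N[v]$. Since $\Delta(b')$ is a quotient of that projective cover, (4.2) follows. ∎

Partition $I$ into classes $C=O\cup\tau O$, where $O$ is an orbit of multiplication by $q^2$. The graph of multipartitions is a product over these classes. The invariants (2.3) in one factor do not depend on the other factors, and they equal $1$ on mixed squares. By Lemma 2.1 we may use the product weighting, with $\sigma=1$ on mixed squares.

Crossings between different classes are then isomorphisms. So $A$ is equivalent to a quotient of $\bigotimes_CA_C$, where $A_C$ is the full subcategory on words in $C$. It remains to prove that each $A_C$ is positive.

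## 5. A model in Soergel bimodules

### 5.1. Particles

Let $O=\tau O$ be a finite orbit. Fix $D'\subseteq O\cap\{\pm q\}$, a set $F\subseteq O\cap\{\pm1\}$ with $|F|\le1$, and $\xi_1,\dots,\xi_N\in qO$.

Consider the space of functions on $\mathbb R^N$ spanned by the coordinates $w_1,\dots,w_N$, the constant function $-1$, and $\|\cdot\|^2$. Let $S$ be its complex symmetric algebra, with generators in degree $2$. Call the generator given by the constant function $h$.

At $\nu\in\mathbb Z^N$, particle $a$ has *position* $P_a(\nu)=(\xi_aq^{2\nu_a},w_a+\nu_ah)$. We also use signed particles, with $P_{-a}=\bar P_a$. Moving $a$ increases $\nu_a$ by one, and moving $-a$ decreases it by one.

Moving a signed particle from position $(\xi,x)$ is an edge with label $(q\xi,x+h/2)$. The linear form of this label vanishes at the midpoint of the edge. For $i\in F$, add at every vertex a self-reverse loop with label $(i,0)$. Two steps are swappable if they move different particles, or if exactly one of them is a loop.

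Fix signs $c_i$. For $t$ of residue $i$ put
$$k_\nu(t)=c_i\,\frac{\prod_{d\in D'}\langle t,\mathsf d\rangle}{\prod_{(\nu;y)}\langle t,y\rangle},\qquad \kappa(\nu;y)=\operatorname*{Res}_{t=y}k_\nu(t)\,dx,\qquad\sigma(\nu;y,y')=\beta(y,y').$$
A move changes only the two edges of the moving particle. This shows that $k_\nu$ satisfies the recursion in (2.2). Hence (W1) and (W2) hold, and for a non-loop edge $\varepsilon=(\nu;y)$,
$$\kappa(\bar\varepsilon)^{-1}=\beta(y,\bar y)/k_\nu(\bar y).\tag{5.1}$$
In particular, $\eta(\varepsilon)$ is given by (2.3) with $k_\nu$ in place of $k_\lambda$.

Define dots, cups, caps and crossings as in Section 2, on paths from $0$. One entry of (2.1) is undefined, namely the diagonal entry at two consecutive loops. Set it equal to $-k^{(0)}/k^{(-1)}$, where $k_\nu(i,x)=k^{(-1)}x^{-1}+k^{(0)}+\cdots$.

Throughout this section, paths have bounded length. The number of edges of each residue at $0$ is $M+O(1)$, where $M$ is large and the implied constants do not depend on $M$.

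The *roots* are the following linear forms:

* **(R1)** $\langle P_a(\nu),P_b(\nu)\rangle$, when $a\ne\pm b$ and the residues agree;
* **(R2)** the linear form of a position with residue $\xi=\pm1$, when $q\xi\notin D'$;
* **(R3)** the linear form of a non-loop edge with residue in $F$.

Their zero sets in $\mathbb R^N$ are the *walls*. Reflection in a wall preserves the graph and its residues, so it permutes the walls. These reflections generate an irreducible affine Weyl group $\Gamma$, containing one of type $\tilde D_N$. The generators of $S$ span its Kac–Moody realization, which is reflection faithful.

The stabilizer $\Gamma_\nu$ is a product of symmetric groups, one for each pair $\xi\ne\xi^{-1}$ of position residues, and of groups of type $B$ or $D$ for $\xi=\pm1$. Type $D$ occurs when $q\xi\in D'$. The group $\Gamma_\nu$ is transitive on the non-loop edges of a given residue at $\nu$. Put $Z_\nu=S^{\Gamma_\nu}$.

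Define a ring $T_\nu(i)$ of $S$-valued functions on the edges of residue $i$ at $\nu$. For $i\notin F$, take all $\Gamma_\nu$-equivariant functions. For $i\in F$, take $Z_\nu[x]$. By classical invariant theory, $T_\nu(i)=Z_\nu[x]$ unless $i\in D'$. In that case there is one more generator, the product of the other coordinates of the type $D$ factor.

The invariant ring of the endpoint acts on $T_\nu(i)$ on the right; for $i\in F$ this is checked in the next proof. Identifying rings along $\Gamma$-orbits, put
$$\mathsf M(\mathbf i)=S\otimes_{Z}T(i_1)\otimes_Z\cdots\otimes_ZT(i_n).$$
This is a free $S$-lattice in the path space. It is spanned by products of equivariant functions of single steps.

**Lemma 5.1.** Each $\mathsf M(\mathbf i)$ is a singular Soergel bimodule. The category of these bimodules is positive.

*Proof.* If $i\notin F$, no wall strictly separates the ends of an edge $\nu\to\nu'$ of residue $i$. After conjugation, both ends lie in the closure of a fixed alcove. Then $T_\nu(i)=S^{\Gamma_\nu\cap\Gamma_{\nu'}}$ is a generating singular Soergel bimodule.

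Suppose $i\in F$. Let $o$ be the midpoint of one of the $m$ non-loop edges of residue $i$ at $\nu$. Consider the singular Bott–Samelson bimodule
$$T'=S^{\Gamma_\nu\cap\Gamma_o}\otimes_{S^{\Gamma_o}}S^{\Gamma_\nu\cap\Gamma_o}.$$
It consists of functions of an edge together with a choice to cross it or to stay. Let $w$ be the linear form of the edge. Let $x$ equal $w$ on crossing and $0$ on staying. A $Z_\nu$-basis of $T'$ is $w^j,w^jx$ for $0\le j<m$.

Now $T_\nu(i)=Z_\nu+xT'$ is a sub-bimodule. The elements $w^{j-1}(w-x)$ for $1\le j<m$ span a complement. They vanish on crossing, so this complement is also a sub-bimodule. Hence $T_\nu(i)$ is a summand of $T'$.

Positivity follows from Soergel's conjecture, proved in [EW], together with its singular version and the Hom formula in [Wi]. ∎

Bimodule maps between the $\mathsf M(\mathbf i)$ are exactly the $S$-linear maps preserving the endpoints of paths.

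Shift $\mathsf M(\mathbf i)$ so that $\varphi$ has degree $\deg\varphi(p)+\frac12\sum_{\varepsilon\in p}\deg\kappa(\varepsilon)$. The shift depends only on $\mathbf i$. Cups and caps then have degree $\frac12\deg\eta=O(1)$. By the recursion for $k_\nu$, crossings have degree $-a_{ij}$.

**Lemma 5.2.** Diagrams preserve the lattices $\mathsf M(\mathbf i)$.

*Proof.* All formulas are $\Gamma$-equivariant. So it suffices to treat one or two steps from a vertex $\nu$. Dots are clear.

The map $f\mapsto\sum\kappa(\varepsilon)f(\varepsilon)$ is a Frobenius trace $T_\nu(i)\to Z_\nu$. It is Euler's trace for $Z_\nu[x]$, and a multiple of the Demazure trace when $i\in D'$. The cap is multiplication followed by this trace. The cup is the Casimir element of the reverse extension. So both preserve the lattices.

For a polynomial $f(x_1,x_2)$ on the word $ij$, we claim that
$$\psi f=\psi^0f-\delta_{j,\tau i}\,\Pi(x_2)\,\mathrm{cup},\tag{5.2}$$
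where $\psi^0$ is as in (3.3) and $\Pi$ is the polynomial part of $k_\nu(i,x)f(x,-x)$.

On non-closed paths this is immediate, using $\beta(y,y^+)=0$. On a closed path, the sum of all finite residues of $k_\nu(i,x)f(x,-x)/(x-x_2)$ is $\Pi(x_2)$. The residues at edges give the $\mathsf e$-term of (2.1). By (5.1), the residue at $x_2$ gives the term $\beta\cdot sf$. At two loops there is a double pole at $0$, and our choice of the diagonal entry gives (5.2) again.

This proves the lemma unless $i$ or $j$ lies in $D'$. In that case we check after localizing at each height-one prime of $S$, which suffices because the lattices are free. Polynomials still span the lattice, except at primes generated by the linear form of a position with residue in $q^{-1}D'$. Such a form is not a root. At such a prime, the lattice consists of all functions and the entries of $\psi$ have no pole. ∎

### 5.2. Morphisms of bounded degree

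A path *meets* a wall at any vertex lying on it. It also meets a wall of type (R3) at a step crossing it, and at a loop based at an end of an edge crossing it.

Let $\alpha$ be a root, and choose $c$ meetings of a path $p$ with its wall. They cut the part of $p$ after the first meeting into $c$ segments. For a set $J$ of segments, let $p^J$ be obtained by reflecting those segments. At the cuts, exchange loops and crossing steps as needed. The path $p^J$ has the same residues as $p$. For $\varphi\in\mathsf M(\mathbf i)$,
$$\sum_J(-1)^{|J|}\varphi(p^J)\equiv0\pmod{\alpha^c}.\tag{5.3}$$
To see this, record the choice of $J$ by signs $\epsilon_1,\dots,\epsilon_c$. An equivariant function of a step in segment $k$ has the form $f_0+\epsilon_k\alpha f_1$. The dot at a cut of type (R3) is $(\pm\epsilon_{k-1}\alpha\pm\epsilon_k\alpha)/2$, where $\epsilon_0=1$. So $\varphi(p^J)$ is a polynomial in the $\epsilon_k\alpha$, with coefficients independent of $J$. This gives (5.3).

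**Proposition 5.3.** Fix $n$ and a degree bound. For large $M$, every morphism $\mathsf M(\mathbf i)\to\mathsf M(\mathbf j)$ of degree below the bound, between words of equal parity and length at most $n$, is an $S$-combination of diagrams. Apart from dots, these diagrams belong to a finite list independent of $M$ and of the bound. They pass through words of length at most $3n$.

*Proof.* Bend all strands to the top. We must then treat a homogeneous $\varphi\in\mathsf M(\mathbf i)$ supported on closed paths, where $\mathbf i$ has length $2l$. Its values are polynomials of ordinary degree at most $lM+O(1)$.

Being supported on closed paths means being killed by $x_1+\dots+x_{2l}$. Since $S$ is free over $Z_0$, we may assume that $\varphi$ is $\Gamma_0$-equivariant.

Call a closed path *generic* if it moves $l$ different particles. Each of them goes out and comes back. This defines a matching of the $2l$ steps, the *type* of the path. The group $\Gamma_0$ is transitive on generic paths with given type and residues.

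**Step 1. If $\varphi\ne0$, its support contains a generic path.**

Choose $p$ in the support moving as many particles as possible, say $l'$.

Consider a move of a particle $a$ which is not its last move. There are $M+O(1)$ unused signed particles $b$ whose position has the same residue as the new position of $a$. Each gives a meeting with a wall of type (R1). Likewise, each loop meets $M+O(1)$ walls of type (R3) belonging to unused particles.

For each wall, apply (5.3) to all these meetings. If $J\neq\emptyset$, then $p^J$ is either not closed or moves more particles, so $\varphi(p^J)=0$. Hence $\varphi(p)$ has $(2l-l')(M+O(1))$ linear factors, counted with multiplicity. For large $M$ this forces $l'=l$.

**Step 2. A diagram for each type.**

A nonempty matching has either an arc joining neighbours, or two neighbours whose arcs cross. To see this, consider a shortest arc. So a type $\pi$ can be built from cups and exactly $\operatorname{cr}(\pi)$ crossings, where $\operatorname{cr}(\pi)$ is its number of crossing pairs. Let $\Phi_\pi\in\mathsf M(\mathbf i)$ be the resulting element.

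Say that a path *fits* a matching if matched steps have labels $y,\bar y$. A generic path fits only its type. Every path in the support of $\Phi_\pi$ fits $\pi$ or a matching with fewer crossings. This follows by induction from (2.1): only a swap can add a crossing, while the $\mathsf e$-term reconnects two arcs without adding any.

Consequently, for generic $p$ of type $\pi$, only swap entries contribute to $\Phi_\pi(p)$. Label each arc by its outgoing step. By (5.1) and the recursion for $k_\nu$,
$$\Phi_\pi(p)=\prod_y\frac{\beta(y,\bar y)}{k_0(\bar y)}\ \prod_{y,y',\bar y,\bar y'}\beta(y,\bar y')\ \prod_{y,y',\bar y',\bar y}\frac{\beta(y,\bar y')}{\beta(\bar y,\bar y')}.$$
The last two products run over crossing and nested pairs of arcs, with steps in the order shown.

Write $P_a=P_a(0)$, and name each arc by the signed particle that moves out. Up to a nonzero scalar, $\Phi_\pi(p)$ is the product of the following factors.

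* For each arc $a$: the linear form of $P_a^+$, if it is a root (R2); the linear form of its edge, if it is a root (R3); and $\langle P_a^+,P_b\rangle$ for each unused signed particle $b$.
* For each pair of arcs $a,b$, with $a$ starting first: the product $\langle P_a^+,P_b\rangle\langle P_a^+,\bar P_b\rangle$, times the extra factor in this table.

| arcs | route of $(\nu_a,\nu_b)$ | extra factor |
|---|---|---|
| disjoint | $00,10,00,01,00$ | $\langle P_b^+,P_a\rangle\,\langle P_a^+,\bar P_b\rangle$ |
| crossing | $00,10,11,01,00$ | $\langle P_b^+,P_a\rangle\,\langle P_a^+,\overline{P_b^+}\rangle$ |
| nested | $00,10,11,10,00$ | $\langle P_a,P_b\rangle\,\langle P_a^+,\overline{P_b^+}\rangle$ |

**Step 3. Divisibility.**

Choose a generic $p$ in the support of $\varphi$ whose type $\pi$ has the most crossings. We claim that $\Phi_\pi(p)$ divides $\varphi(p)$.

The nontrivial factors above are roots. They are pairwise non-proportional, apart from the repeated factor in the disjoint case. Except for $\langle P_a,P_b\rangle$, each has a wall that $p$ meets and that does not contain $0$. Reflecting the tail of $p$ then gives a non-closed path. So each of these roots divides $\varphi(p)$, by (5.3).

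Two factors remain.

* For nested arcs, reflect the tail after $11$ in the wall $\nu_a=\nu_b$. This makes the two arcs cross.
* For disjoint arcs, the wall $\nu_a+\nu_b=1$ is met at $10$ and at $01$. Reflecting only the segment between them makes the arcs cross. The other two nonempty choices of $J$ give non-closed paths.

Replacing two non-crossing arcs by the crossing pair with the same endpoints strictly increases the total number of crossings. So $\varphi$ vanishes on all these new paths, and (5.3) supplies the remaining factors.

**Step 4. Induction.**

The quotient $\varphi(p)/\Phi_\pi(p)$ has bounded degree, and it is invariant under the stabilizer of $p$ in $\Gamma_0$. This stabilizer is a product of classical Weyl groups of large rank on the unused particles. Its invariants of bounded degree are generated by $h$, $\|\cdot\|^2$, the used coordinates and power sums. Indeed, the extra invariant in type $D$ has large degree.

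The quotient is therefore the value at $p$ of a polynomial $f$ in the dots, with coefficients in $Z_0$. By equivariance, $\varphi-f\Phi_\pi$ vanishes on all generic paths of type $\pi$. By Step 2 it agrees with $\varphi$ on every other type with at least as many crossings.

Repeating this, we reach an element that vanishes on all generic paths. It is zero by Step 1. ∎

**Corollary 5.4.** Fix $n$ and $L\ge3n$. On words of one parity and length at most $n$, let $\mathcal I$ be the $S$-span of the diagrams passing through words of length at most $L$. For large $M$, the category $\mathcal I$ is positive.

*Proof.* Let $\mathcal H\supseteq\mathcal I$ be the category of all bimodule maps. Choose $c\geq0$, independent of $M$, such that the diagrams in the list of Proposition 5.3 have degree at least $-c$. For large $M$, the categories $\mathcal H$ and $\mathcal I$ agree in degrees at most $c$, and both vanish below $-c$.

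So $\mathcal I$ contains all homogeneous idempotents of $\mathcal H$. It also contains all homogeneous isomorphisms between summands, because such a map and its inverse both have degree at least $-c$. Thus $\mathcal I$ and $\mathcal H$ have the same indecomposable objects, and Lemma 5.1 applies. ∎

## 6. Orbits stable under inversion

**Proposition 6.1.** If $O=\tau O$, then $A_O$ is positive.

*Proof.* Fix $n$. Words of different parity have no morphisms between them, so fix a parity too. Choose $L\ge3n$ such that diagrams through words of length at most $L$ span the morphisms of $\mathcal A_O$ between words of length at most $n$.

Only finitely many residues occur in these diagrams, and they have the form $\pm q^a$. If $O$ is infinite, replace $q$ by a root of unity of large order. Keep the signs and exponents of the $u_j\in O$ and of the elements of $D\cap O$. This does not change the invariants (2.3) on the relevant part of the graph. So we may assume that $O$ is finite.

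**Choice of model.** If an even number of the $u_j$ lie in $O$, take $F=\emptyset$ and $D'=D\cap O$. Otherwise introduce an auxiliary label $\mathsf u_0$ as follows. Note that if $O$ contains neither $1$ nor $-1$, then it contains $q$.

| case | $\mathsf u_0$ | $F$ | $D'$ |
|---|---|---|---|
| (a) some $i=\pm1$ lies in $O$ | $(i,0)$ | $\{i\}$ | $D\cap O$ |
| (b) otherwise, with $q\in D$ | $(q^{-1},-h/2)$ | $\emptyset$ | $(D\cap O)\setminus\{q\}$ |
| (c) otherwise, with $q\notin D$ | $(q,h/2)$ | $\emptyset$ | $(D\cap O)\cup\{q\}$ |

Divide the labels $\mathsf u_j$ with residue in $O$, including $\mathsf u_0$ if present, into pairs. For a pair $y=(i,x)$, $y'=(i',x')$, choose a large $m$ with $ii'=q^{2m}$, and impose the relation $x+x'=mh$. Let $R'$ be the resulting quotient of $R$.

To this pair attach a *string* of $m$ particles, whose forward edges at $0$ specialize to $(iq^{-2a},x-ah)$ for $0\le a<m$. This determines the $\xi_a$ and a map $S\to R'$, sending $\|\cdot\|^2$ to $0$. Let $\mathfrak p$ be its kernel. A string is equidistributed among the residues up to a bounded error. So Section 5 applies when the strings are long.

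After specialization, the $2m$ edge labels of a string consist of $y$, $y'$ and pairs of the form $y'',\bar y''$. By the table, $k_0$ and $k_\emptyset$ therefore differ on $O$ only by the signs $c_i$ and by factors $\langle t,y''\rangle\langle t,\bar y''\rangle$. Under $t\mapsto\bar t$, such a factor changes by a sign. That sign is trivial when the residue of $t$ is fixed by $\tau$. We can thus choose the $c_i$ so that
$$k_0(t)/k_0(\bar t)=k_\emptyset(t)/k_\emptyset(\bar t)\quad\text{over }R'.\tag{6.1}$$

**Good paths.** Call a path *good* if it meets no wall whose root lies in $\mathfrak p$. For paths of length at most $L$, this means that the particles of each string keep distinct positions, that the auxiliary end does not move, and that no loop is used. Indeed, moving the auxiliary end meets such a wall of type (R3), (R2) or (R1) in cases (a), (b) or (c), respectively.

The displacements at each remaining end of a string form a partition. This identifies good paths with paths of multipartitions, preserving labels.

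On a good edge, $\kappa^{-1}$ is a nonzero scalar times a product of roots outside $\mathfrak p$. The values of $\sigma$ on good squares are likewise units at $\mathfrak p$. So the particle weighting specializes to a weighting on multipartitions of size at most $L$. By (6.1), its invariants are the specializations of (2.3).

**Restriction to good paths is a functor.** Localize at $\mathfrak p$. At a good vertex, $S_{\mathfrak p}\otimes T_\nu(i)$ consists of all functions on edges, with one exception. In case (a), the loop and the auxiliary edge form a single summand.

Proceeding step by step, $\mathsf M(\mathbf i)_{\mathfrak p}$ splits into one copy of $S_{\mathfrak p}$ for each good path, and further summands $X$. Each $X$ consists of paths with a common good beginning, which then meet the wall of a root $\alpha\in\mathfrak p$.

The reflection $s$ in this wall acts on $X$, by reflecting tails and acting on values. The module $X$ is spanned by $s$-invariant functions. For the exceptional pair of edges, use $1$ and $x-\alpha/2$, where $\alpha$ is the linear form of the auxiliary edge. Hence $(f-sf)/\alpha\in X$ for every $f\in X$.

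Consider the entry of a composite of two morphisms between good paths ending at $\nu$. The contribution of $X$ is $\ell(f)$, where $f\in X$ is supported on paths ending at $\nu$, and $\ell:X\to S_{\mathfrak p}$ kills functions supported on the other paths. Since $s\nu\ne\nu$,
$$\ell(f)=\alpha\,\ell\big((f-sf)/\alpha\big)\in\mathfrak pS_{\mathfrak p}.$$
So taking the entries between good paths, modulo $\mathfrak p$, respects composition. It sends each diagram to the same diagram for the specialized weighting.

**Conclusion.** By Lemma 2.1, on multipartitions of size at most $L$ we may choose the standard weighting with values in the group generated by its invariants. For long strings, none of the finitely many linear forms involved vanishes in $R'$. So $R'\otimes\mathcal A_O$, on words of length at most $n$, acts on the specialized path spaces.

This action is faithful. Dots separate paths, and swaps, cups and caps connect all paths with the same endpoint. So the image spans all endpoint-preserving matrices over $\operatorname{Frac}R'$. The source is free of that same rank, by (K1) and (K2).

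By Lemma 2.1, the specialized standard weighting and the specialized particle weighting differ by a gauge. We obtain a graded functor $\mathcal I\to R'\otimes\mathcal A_O$ taking each diagram to itself. Its composite with the quotient map to $A_O$ is full, by the choice of $L$. Now apply Corollary 5.4. ∎

## 7. The other orbits

**Proposition 7.1.** If $C=O\sqcup\tau O$, then $A_C$ is positive.

*Proof.* The set $D$ does not meet $C$. So we may discard the parameters outside $C$ and assume that $\mathcal A=\mathcal A_C$. We may also assume that some $u_j$ lies in $\tau O$.

Call component $j$ *inner* if $u_j\in\tau O$, and *outer* otherwise. Call words in $\tau O$ *down*, and words in $O$ *up*. On up words and on down words, dots and crossings satisfy the KLR relations, by (3.3).

At $v=1$, the commutator $[B_i,B_{\tau j}]$, for $i,j\in O$, acts by a scalar on the class of each word. So the classes of the *ordered* words, consisting of a down word followed by an up word, span $V|_{v=1}$. By Proposition 4.1, every indecomposable object occurs in an ordered word. It suffices to prove positivity on ordered words of length at most $n$.

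Let $\mathcal A'$ be the category for the inner parameters alone, with scalars extended to $R$. Put $\chi(t)=\prod_{j\text{ outer}}\langle t,\mathsf u_j\rangle$. Restrict the weighting of $\mathcal A$, and replace $\kappa(\lambda;y)$ by $\kappa(\lambda;y)\chi(y)$. This gives a standard weighting for $\mathcal A'$. Denote its caps and cups by $\mathrm{cap}'$ and $\mathrm{cup}'$.

**Step 1. Extremal objects.**

On classes of objects of $\mathcal A'$, down letters act as the $F_i$ and up letters as the $E_i$. We claim that each extremal vector is the class of a rank one object $X$ with the following property:

$(*)$ Every morphism $X\mathbf i\to X\mathbf j$ is a combination of diagrams placed to the right of $X$.

This holds for the empty word. Suppose it holds for $X$, and that $E_i[X]=0$. Let $a$ be the $i$-weight of $[X]$, and put $\mathbf k=i^a$ and $\bar{\mathbf k}=(\tau i)^a$.

The nil-Hecke relations split $X\mathbf k$ into $a!$ shifted copies of an object $X'$. Its class $F_i^{(a)}[X]$ is a single multipartition. Similarly, $X'\bar{\mathbf k}$ is a sum of shifted copies of $X$. Write $X\mathbf k=X'\otimes U$ and $X'\bar{\mathbf k}=X\otimes U'$, with $U,U'$ free over $R$.

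By adjunction, the nested cups and caps between $X'$ and $X'\bar{\mathbf k}\mathbf k=X'\otimes U'\otimes U$ are a perfect copairing and a perfect pairing. Hence there is $f_0\in\operatorname{End}U$ with $\mathrm{cap}'\,(1\otimes f_0)\,\mathrm{cup}'=1$.

Given $f:X'\mathbf i\to X'\mathbf j$, property $(*)$ for $X$ expresses $f_0\otimes f:X\mathbf k\mathbf i\to X\mathbf k\mathbf j$ by diagrams. Place these diagrams to the right of $X'\bar{\mathbf k}$, and close up $\bar{\mathbf k}\mathbf k$. The result is $f$. This proves $(*)$ for $X'$, and the claim follows by induction.

An integrable highest weight module is the directed union of its Demazure modules, which are generated from extremal vectors by the $E_i$. By Proposition 4.1, we can therefore choose $X$ so that every down word of length at most $n$ is a summand of a sum of shifts of objects $X\mathbf k$, with $\mathbf k$ up. By $(*)$ and Lemma 3.2, all morphisms between the $X\mathbf k$ are generated by dots and crossings on $\mathbf k$.

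**Step 2. A category containing the ordered words.**

For $P\in\operatorname{Kar}\mathcal A'$ and an up word $\mathbf i$, let $(P\,|\,\mathbf i)$ be the path space of $P$, continued by paths with residues $\mathbf i$ in the full graph. Define
$$\mathsf r:(P\,|\,j\mathbf i)\to(Pj\,|\,\mathbf i),\qquad \mathsf r^*:(Pj\,|\,\mathbf i)\to(P\,|\,j\mathbf i).$$
The map $\mathsf r$ restricts to paths whose step $j$ moves an inner box. The map $\mathsf r^*$ extends by zero and multiplies by $\chi$ of that step.

The degrees of edges for $\mathcal A'$ are those for $\mathcal A$, shifted by $\frac12\deg\chi$. So both maps have degree $\frac12\deg\chi$. Let $\mathcal T$ be the category generated by $\mathsf r$, $\mathsf r^*$, the morphisms of $\mathcal A'$, and dots and crossings on $\mathbf i$.

We claim that $\mathcal T$ agrees with $\mathcal A$ on the objects $(\mathbf k\,|\,\mathbf i)=\mathbf k\mathbf i$ with $\mathbf k$ down. By Lemma 3.2, $\mathcal A$ and $\mathcal A'$ agree on down words. The cap and cup of $\mathcal A$ across the bar are $\mathrm{cap}'\,\mathsf r$ and $\mathsf r^*\,\mathrm{cup}'$.

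Every matching of ordered words has a minimal diagram using only these caps and cups, and crossings on either side of the bar. To construct it, repeatedly bring the ends of an innermost cap to the bar and remove it. Do the same for cups, and permute the remaining strands. So $\mathcal A\subseteq\mathcal T$ on ordered words, by Lemma 3.2.

Conversely, every object of $\operatorname{Kar}\mathcal A'$ is a summand of a sum of shifted down words. So it suffices to consider $f\mathsf r$ with $f\in\mathcal A'(\mathbf kj,\mathbf k')$, and $\mathsf r^*f$ with $f\in\mathcal A'(\mathbf k',\mathbf kj)$, where $\mathbf k,\mathbf k'$ are down. By adjunction, $f$ is a morphism of down words composed with $\mathrm{cap}'$ or $\mathrm{cup}'$. Both composites therefore lie in $\mathcal A$. This proves the claim.

**Step 3. A KLR algebra.**

On the objects $(X\mathbf k\,|\,\mathbf i)$ with $\mathbf k,\mathbf i$ up, regard the bar as a strand with a new colour $\infty$. Let its dot be zero, and let $\mathsf r,\mathsf r^*$ be its crossings. We check the KLR relations with $Q_{j\infty}=\chi(j,x-x_\infty)$.

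The function $\chi$ vanishes on the first box of each outer component. So $\mathsf r\mathsf r^*$ and $\mathsf r^*\mathsf r$ are both multiplication by $\chi$.

A crossing $\psi$ commutes with $\mathsf r\mathsf r$ and with $\mathsf r^*\mathsf r^*$, because it preserves endpoints and commutes with $\chi(y_1)\chi(y_2)$. Finally, on $(Pi\,|\,j)$,
$$\mathsf r\psi\mathsf r^*-\mathsf r^*\psi\mathsf r=\psi\chi(y_1)-\chi(y_2)\psi=\delta_{ij}\frac{\chi(y_1)-\chi(y_2)}{x_1-x_2}.$$

We thus have a graded functor from a KLR category over $R$ to $\mathcal T$. By Step 1, its image contains idempotents cutting out the ordered words of length at most $n$. It also contains every factor of the minimal diagrams in Step 2. Hence, on these words, $\mathcal A$ is a full subcategory of the Karoubi envelope of a quotient of this KLR category.

Modulo $R_{>0}$, the KLR category is that of a quiver without loops. Its algebras are Ext algebras of semisimple complexes [VV], so it is positive. Therefore $A_C$ is positive. ∎

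Propositions 6.1 and 7.1 prove Theorem B. Hence (4.2) holds and $P(b)=G^\imath(b)$. Parts (2)–(4) of Theorem A now follow from Section 4.1. ∎
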